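# The critical dimension for $n$-harmonic maps with rough domain metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that weakly $n$-harmonic maps from an $n$-dimensional domain with a bounded measurable metric into an arbitrary closed manifold are Hölder continuous if $n\le 6$, and that they can be discontinuous for every $n\ge 7$. For weakly $p$-harmonic maps on doubling spaces of dimension $p\ge2$ with a Poincaré inequality, the corresponding threshold is $(5+\sqrt{17})/2$. In particular, on the first Heisenberg group and on three-dimensional contact manifolds, the Hajłasz–Strzelecki theorem for sphere-valued maps extends to all closed targets.

## 1 Introduction

Let $\mathcal N\subset\mathbb R^N$ be a smooth closed submanifold, and let $\Pi(y)$ be the orthogonal projection onto $T_y\mathcal N$. A map $u\in W^{1,p}(D,\mathcal N)$ is *weakly $p$-harmonic* if
$$\int_D|du|^{p-2}\langle du,d(\Pi(u)\varphi)\rangle=0\tag{1.1}$$
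for all compactly supported $\varphi\in W^{1,p}\cap L^\infty(D,\mathbb R^N)$. We consider the critical case, in which $p$ is the dimension of $D$.

For $p=2$, solutions are continuous by Hélein's theorem [11]. Rivière [20] explained this by the fact that (1.1) can be written with an antisymmetric potential. Indeed, since $\Pi\,d\Pi\,\Pi=0$, it is equivalent to
$$\int_D|du|^{p-2}\langle du,d\varphi+\Omega\varphi\rangle=0,\qquad \Omega=u^*\Gamma,\quad\Gamma=\Pi\,d\Pi-d\Pi\,\Pi.\tag{1.2}$$
Hélein's theorem remains true if the metric of the domain is only bounded and measurable, see Ishizuka and Wang [13].

In higher dimensions, continuity is known for spheres and homogeneous targets [6, 26, 28]. For spheres the domain need not be Euclidean. Hajłasz and Strzelecki [9] treated Hörmander vector fields, with $p$ the homogeneous dimension, by an argument based on volume doubling and the Poincaré inequality.

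For general targets this is a long-standing problem, surveyed in [24]. The results in [16, 18] concern the flat metric and assume additional regularity of $u$. Moreover, Martino and Schikorra [17] and Schlagenhauf [25] showed that for $n\ge3$ the antisymmetry of $\Omega\in L^n$ does not imply continuity.

We determine when continuity holds for *all* targets, with *no* smoothness of the domain. The answer depends on the dimension. A metric $g$ on a subset of $\mathbb R^n$ is called *rough* if it is measurable and $\Lambda^{-1}I\le g\le\Lambda I$ for some $\Lambda$.

**Theorem 1.1.**

*(i) Let $2\le n\le6$ and let $g$ be a rough metric on an open set $D\subset\mathbb R^n$. Then every weakly $n$-harmonic map from $(D,g)$ into a closed manifold is locally Hölder continuous.*

*(ii) Let $n\ge7$. Then there are a rough metric $g$ on the unit ball $B\subset \mathbb R^n$, a smooth two-torus $\mathcal N$, and a weakly $n$-harmonic map $(B,g)\to\mathcal N$ which is locally Lipschitz away from the origin and has no limit at the origin.*

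For the second result, let $X$ be a locally compact length space with a Radon measure $\mu$ of full support. Let $f\mapsto df$ be a linear map from Lipschitz functions to $L^\infty(X,\mathbb R^k)$. We call $(X,\mu,d)$ a *$p$-space* if, locally in $X$, there are $\Lambda\ge1$ and $q\in[1,p)$ such that for all Lipschitz $f$ and all small $r\le R$,
$$|df|\le\Lambda\operatorname{Lip}f\ \text{ a.e.},\qquad \mu(B_R(x))\le\Lambda(R/r)^p\mu(B_r(x)),\tag{1.3}$$
$$[f-f_{B_r(x)}]_{1,B_r(x)}\le\Lambda r\,[df]_{q,B_{\Lambda r}(x)}.\tag{1.4}$$
Here $\operatorname{Lip}f$ is the pointwise Lipschitz constant, $f_B$ is the mean value, and $[f]_{q,B}=(\mu(B)^{-1}\int_B|f|^q)^{1/q}$. The space $W^{1,p}$ is defined by completion, and (1.1) keeps its meaning. Set
$$p_*=\frac{5+\sqrt{17}}2=4.56\ldots,$$
the larger root of $(p-1)(p-2)=2p$.

**Theorem 1.2.**

*(i) If $2\le p<p_*$, every weakly $p$-harmonic map from an open subset of a $p$-space into a closed manifold is locally Hölder continuous.*

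*(ii) If $p>p_*$, there is a discontinuous weakly $p$-harmonic map from an open subset of a $p$-space into a smooth two-torus.*

Hörmander vector fields of local homogeneous dimension $Q$ define a $Q$-space, see [8, Chapter 11]. So for $Q\le4$, subelliptic $Q$-harmonic maps into arbitrary closed manifolds are Hölder continuous. This covers the first Heisenberg group, all three-dimensional contact sub-Riemannian manifolds, and the Grushin plane. Ahlfors $p$-regular complete length spaces with a $p$-Poincaré inequality, equipped with Cheeger's differential, are also $p$-spaces [2, 15].

We do not decide the endpoint $p=p_*$. Our counterexamples say nothing about smooth metrics with $n\ge7$, or about smooth vector fields with $Q\ge5$.

Here is the idea of the proof. At a possible singularity, $u$ should run infinitely far along a curve, with decreasing speed. We would like to test the equation with the unit tangent of that curve, and we use the following substitute. For $\psi\in\mathbb R^N$ with $|\psi|\le1$ put
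$$L_\psi=I-\psi\otimes\psi,\qquad S_\psi=L_\psi^{1/2}.$$
A *direction field* for $u$ on a ball $B$, with *defect* $E\in L^p(B)$, is a map $\psi\in W^{1,p}(B,\mathbb R^N)$ such that $|\psi|\le1$ and
$$d\psi+\Omega\psi=L_\psi du+S_\psi E.\tag{1.5}$$

As in Rivière–Struwe [21] and Schikorra [23], we measure decay in a Morrey norm with exponent below the natural one. Increase $q$ so that $p^2/(p+1)<q<p$, and set
$$A(B)=\sup_{B_r(y)\subset B}r\,[du]_{q,B_r(y)}.$$
We call $u$ *$\varepsilon$-normalized* if distance and measure have been rescaled so that a given small ball in $D$ becomes $B_{20}=B_{20}(x_0)$, with
$$\mu(B_1)=1,\qquad\|du\|_{p,B_{20}}\le\varepsilon .$$
We then write $A=A(B_{20})$. By (1.3) we have $A\lesssim\varepsilon$, and we may assume $A>0$. The regularity statements follow from the next two theorems.

**Theorem 1.3.** *For $\sigma\in(0,1)$ and $C_0\ge1$ there are $\theta,\varepsilon\in(0,\frac12)$ with the following property. Let $u$ be an $\varepsilon$-normalized weakly $p$-harmonic map on a $p$-space, $p\ge2$. Suppose that $u$ has a direction field on $B_1$ with*
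$$\int_{B_1}|du|^{p-2}\big(|S_\psi du|^2+|E|^2\big)\le C_0A^{p-1+2\sigma},\qquad \mu\big(B_1\cap\{|\psi|>\tfrac12\}\big)\le C_0e^{-1/(C_0A)}.\tag{1.6}$$
*Then $\theta\,[du]_{q,B_\theta}\le A/2$.*

**Theorem 1.4.** *Suppose that*

*(I) $X$ is a $p$-space with $2\le p<p_*$, or*

*(II) $X$ is an open subset of $\mathbb R^n$ with a rough metric, and $p=n\in\{5,6\}$.*

*Then there are $\sigma,C_0,\varepsilon$ such that every $\varepsilon$-normalized weakly $p$-harmonic map has a direction field on $B_1$ satisfying (1.6).*

To obtain direction fields, we enlarge $\Omega$ to an $\mathfrak{so}(N,1)$-connection and look for an almost parallel timelike section. Along a curve this is Cartan's development into hyperbolic space, which Hambly and Lyons [10] used for a different purpose. The connection is pulled back by $u$, so its curvature is bounded by $|du\wedge du|\lesssim|du|\,|S_\psi du|$. A general antisymmetric potential has no such bound.

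**Notation.** Constants in $\lesssim$ and $\approx$ depend only on $\mathcal N$, the structural constants and the fixed exponents, and in Section 2 also on $\sigma$ and $C_0$. An inclusion $B_r(y)\subset B_R(x)$ always means $\operatorname{dist}(x,y)+r\le R$. We write $\mathcal M_qf(x)=\sup_{r\le18}[f]_{q,B_r(x)}$. We extend $\Gamma$ to a smooth, compactly supported, $\mathfrak{so}(N)$-valued one-form on $\mathbb R^N$. Throughout Sections 2 and 3,
$$w=|du|^{p-2},\qquad\tau=|S_\psi du|,\qquad s=\frac q{q-p+1}.$$
The exponent $s$ is conjugate to $q/(p-1)$, and $s<pq/(p-q)$ by the choice of $q$. Standard facts are collected in Appendix A.

## 2 Decay below the natural exponent: Proof of Theorem 1.3

The matrix $L_\psi$ is the identity on $\psi^\perp$ and has the eigenvalue $1-|\psi|^2$ in the direction of $\psi$. Hence
$$|L_\psi\xi|\le|S_\psi\xi|\le|\xi|,\qquad(1-|\psi|^2)|\xi|^2\le|S_\psi\xi|^2,\qquad|\xi\wedge\xi'|\le|L_\psi\xi||\xi'|+|\xi||L_\psi\xi'|.\tag{2.1}$$

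**Lemma 2.1.** *Let $\psi$ be a direction field on $B$, and let $\zeta=1-|\psi|^2$. For Lipschitz $\chi\ge0$ and for $\varphi\in W^{1,p}\cap L^\infty$, both compactly supported in $B$,*
$$\int\chi w\tau^2\le\int\chi w|E|^2+2\int|du|^{p-1}|\psi||d\chi|,\tag{2.2}$$
$$\Big|\int\zeta w\langle du,d\varphi\rangle\Big|\lesssim\|\varphi\|_\infty\int_Bw(\tau^2+|E|^2).\tag{2.3}$$

*Proof.* By (1.5),
$$\langle du,d\psi+\Omega\psi\rangle=\tau^2+\langle S_\psi du,E\rangle\ge\tfrac12(\tau^2-|E|^2).$$
Testing (1.2) with $\chi\psi$ gives (2.2).

Since $\Omega$ is antisymmetric, $d\zeta=-2\langle S_\psi\psi,S_\psi du+E\rangle$. Also $|S_\psi\psi|\le\sqrt\zeta$. So (2.1) gives
$$|du||d\zeta|\le2\tau(\tau+|E|),\qquad\zeta|du||\Omega|\lesssim\zeta|du|^2\le\tau^2 .$$
Testing (1.2) with $\zeta\varphi$ gives (2.3). ∎

*Proof of Theorem 1.3.* We will first choose $\theta$ and then $\varepsilon$.

**The good set.** Put $t=A^{1-\sigma}$ and
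$$G=\{x\in B_1:\ |\psi|\le\tfrac12,\ |u-u_{B_1}|\le t/2\}.$$
The mean oscillation of $u$ on balls in $B_{20}$ is at most $CA$. By the John–Nirenberg inequality and (1.6), $\mu(B_1\setminus G)\lesssim\exp(-cA^{-\sigma})$. Since $q<p$, Hölder's inequality yields
$$\|du\|_{q,B_1\setminus G}\lesssim A^2.\tag{2.4}$$

**A Caccioppoli inequality.** Let $\Psi(r)=\int_{B_r\cap G}|du|^p$, and let $\theta\le r\le\frac12$. If $\varepsilon$ is small, then $|u_{B_{2r}}-u_{B_1}|\le C_\theta A\le t/2$.

The map $T(z)=z(1+|z|^2/t^2)^{-1/2}$ satisfies $|T(z)|\le\min\{t,|z|\}$. Its differential is symmetric and positive, and it is at least $2^{-3/2}I$ for $|z|\le t$. Choose $\chi$ with $\chi=1$ on $B_r$, support in $B_{3r/2}$, and $|d\chi|\lesssim1/r$. Apply (2.3) to $\varphi=\chi T(u-u_{B_{2r}})$. With the Sobolev–Poincaré inequality (A.1) we obtain
$$\Psi(r)\lesssim\frac1r\int_{B_{2r}}|du|^{p-1}|u-u_{B_{2r}}|+A^{p+\sigma}\lesssim\mu(B_{2r})[du]_{q,B_{2r}}^p+A^{p+\sigma}.\tag{2.5}$$
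In particular $\Psi(\frac12)\lesssim A^p$.

**Hole filling.** Let $0<\lambda<1$. Split $B_{2r}$ into $G\cap B_{\lambda r}$, $G\cap (B_{2r}\setminus B_{\lambda r})$ and $B_{2r}\setminus G$. By (2.4), (2.5) and Hölder's inequality,
$$\Psi(\lambda r)\le C\Big(\frac{\mu(B_{\lambda r})}{\mu(B_{2r})}\Big)^{\frac pq-1}\Psi(\lambda r)+C\big(\Psi(2r)-\Psi(\lambda r)\big)+C_\theta A^{p+\sigma}.$$
By reverse doubling we can fix $\lambda$, independently of $\theta$, so that the first coefficient is at most $\frac12$. Then
$$\Psi(\lambda r)\le\frac{2C}{2C+1}\Psi(2r)+C_\theta A^{p+\sigma}.$$
Iteration gives $\Psi(\theta)\le C\theta^cA^p+C_\theta A^{p+\sigma}$ for some $c>0$. Since $\mu(B_\theta)\gtrsim\theta^p$, this and (2.4) imply
$$\theta[du]_{q,B_\theta}\le C\theta^{c/p}A+C_\theta A^{1+\sigma/p}.$$
Choose $\theta$ so that the first term is at most $A/4$, and then $\varepsilon$ so that the second one is. ∎

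*Proof of Theorems 1.1 (i) and 1.2 (i), assuming Theorem 1.4.* A rough metric defines an $n$-space, and $4<p_*$. So Theorem 1.4 covers all cases.

By (1.3), $R[du]_{p,B_{20R}(x)}\to0$ as $R\to0$, locally uniformly in $x$. Thus Theorems 1.3 and 1.4 apply on all sufficiently small balls. If $B_r(y)\subset B_{\theta R/2}(x)$, we apply them on $B_{20r/\theta}(y)\subset B_{20R}(x)$. This gives
$$A(B_{\theta R/2}(x))\le\tfrac12A(B_{20R}(x)).$$
Hence $A(B_r(x))\le Cr^c$ locally uniformly. Hölder continuity follows from the Poincaré inequality and Campanato's criterion. ∎

## 3 Construction of direction fields: Proof of Theorem 1.4

### 3.1 The hyperbolic connection

Equip $\mathbb R^N\times\mathbb R$ with the Lorentz form $\|(\hat Y,h)\|^2=|\hat Y|^2-h^2$, and let $\mathbb H=\{\|Y\|^2=-1,\ h>0\}$ and $Y_*=(0,1)$. For $Y\in\mathbb H$ we have $|Y|\le\sqrt2h$. On the Lorentz complement $Y^\perp$ the form is positive definite, and $\|V\|\le|V|$ there.

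Define an $\mathfrak{so}(N,1)$-valued one-form on $\mathbb R^N$ by
$$\omega_y(\xi)=\begin{pmatrix}\Gamma_y(\xi)&-\xi\\-\xi^T&0\end{pmatrix}.$$
Its curvature $K=d\omega+\omega\wedge\omega$ is a bounded two-form, so
$$|K_y(\xi,\xi')|\lesssim|\xi\wedge\xi'|.\tag{3.1}$$

**Lemma 3.1.** *Let $U$ and $Y=(\hat Y,h)$ be Sobolev maps into $\mathbb R^N$ and $\mathbb H$, and let $V=dY+(U^*\omega)Y$. Then $V$ takes values in $Y^\perp$, and $\psi=\hat Y/h$ satisfies*
$$d\psi+(U^*\Gamma)\psi=L_\psi dU+S_\psi E\qquad\text{with }|E|=\|V\|/h .$$

*Proof.* The components of $V$ are
$$Z=d\hat Y+(U^*\Gamma)\hat Y-h\,dU,\qquad z=dh-\langle dU,\hat Y\rangle .$$
Since $h\,dh=\langle\hat Y,d\hat Y\rangle$, we get $z=\langle Z,\psi\rangle$. This says that $V\in Y^\perp$, and it gives $\|V\|=|S_\psi Z|$. Moreover,
$$d\psi+(U^*\Gamma)\psi=dU+\frac Zh-\psi\Big\langle dU+\frac Zh,\psi\Big\rangle=L_\psi\Big(dU+\frac Zh\Big).$$
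Take $E=S_\psi Z/h$. ∎

### 3.2 Transport through the scales: Proof of Theorem 1.4 (I)

We transport $Y_*$ along successive regularizations of $u$, in the spirit of Tao's caloric gauge [27]. Since $p<p_*<5$, we can fix $\eta\in(0,\frac16)$ such that $q(1+\eta)<p$ and
$$\nu:=\min\Big\{\frac{2p}{p-2+6\eta},\ 4-6\eta,\ p-\frac12\Big\}>p-1.\tag{3.2}$$

**Regularization.** Let $r_k=6\cdot2^{-k}$ for $k\ge0$. For $x\in B_2$, let $U_k(x)$ be the average of $u$ over $B_4$ with the weight
$$y\mapsto\min\big\{1,\,(2-\operatorname{dist}(x,y)/r_k)_+\big\}.$$
Then $U_0$ is constant, the $U_k$ are Lipschitz, and $U_k\to u$ almost everywhere. Put $\Delta_k=U_{k+1}-U_k$.

For a constant matrix $S$ let $D_k(S)=[S\,du]_{q,B_{3r_k}(x)}$. The normalized weights have integral one, so doubling and (A.1) give
$$|S(U_k(x)-U_k(x'))|\lesssim\operatorname{dist}(x,x')D_k(S)\qquad\text{if }x'\in B_2,\ \operatorname{dist}(x,x')\le r_k.\tag{3.3}$$
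In the same way $|S\Delta_k(x)|\lesssim r_kD_k(S)$. Using (1.3), first for rational $S$, we find that for almost every $x$ and all $S$,
$$r_k^{-1}|S\Delta_k|+|S\,dU_k|+|S\,dU_{k+1}|\lesssim D_k(S).\tag{3.4}$$
Set
$$M_0=\mathcal M_q(\mathbf 1_{B_{20}}du),\qquad M=A+\mathcal M_{q(1+\eta)}M_0,\qquad\rho_k=r_kM/A .$$
Then $|du|\le M_0\le M$ a.e., $\|M\|_{p,B_2}\lesssim1$, and $D_k(I)\le\min\{A/r_k,M_0\}$. Consequently, for small $\varepsilon$,
$$\ell_k:=\sum_{j\ge k}|\Delta_j|\lesssim A\log\Big(1+\frac{r_kM_0}A\Big),\qquad e^{\ell_k}\le(1+\rho_k)^\eta.\tag{3.5}$$

**Transport.** For $x\in B_2$ let $c(t)$, $t\ge0$, be the piecewise affine curve with $c(k)=U_k(x)$. Solve
$$\dot Y+\omega_c(\dot c)Y=0,\qquad Y(0)=Y_*.$$
Then $Y=(\hat Y,h)$ stays in $\mathbb H$, and $|\dot h|\le|\dot c|h$. By Lemma 3.1, $\psi=\hat Y/h$ solves
$$\dot\psi=-\Gamma_c(\dot c)\psi+L_\psi\dot c.\tag{3.6}$$
Let $Y_k(x)$ and $\psi_k(x)$ be the values at time $k$. They are smooth functions of $U_0(x),\dots,U_k(x)$. By (3.6), $\psi_k$ converges almost everywhere to a map which we again call $\psi$, and
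$$|\psi-\psi_k|\lesssim\ell_k,\qquad|\psi|\lesssim A\log(1+6M/A).\tag{3.7}$$
The second estimate in (1.6) follows from (3.7) by Chebyshev's inequality. We also get $\|\psi\|_{s,B_2}\lesssim A\log(1/A)\lesssim A^{1/2}$.

Let $x,y\in B_2$ with $\operatorname{dist}(x,y)\le r_k$, and let $j<k$. Gronwall's inequality for (3.6), together with (3.3) and $|\Delta_j|\lesssim A$, gives
$$|\psi_{j+1}(x)-\psi_{j+1}(y)|\le(1+CA)|\psi_j(x)-\psi_j(y)|+CA\,2^{j-k}.$$
We may assume $1+CA\le\frac32$. Then $|\psi_k(x)-\psi_k(y)|\lesssim A$, and so
$$|\psi(x)-\psi(y)|\lesssim A+\ell_k(x)+\ell_k(y).\tag{3.8}$$

**The defect.** Let $E_j$ be given by Lemma 3.1 for the pair $(U_j,Y_j)$. By the chain rule, the $i$-th component of $dY_j(x)$ is the derivative at $\vartheta=0$ of $Y(j)$ when the vertices of $c$ are moved to $U_k(x)+\vartheta\,d_iU_k(x)$. For this variation, the field $V=\partial_\vartheta Y+\omega_c(\partial_\vartheta c)Y$ satisfies
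$$\dot V+\omega_c(\dot c)V=K_c(\dot c,\partial_\vartheta c)Y,\qquad V(0)=0.$$
Both $V$ and the right-hand side lie in $Y^\perp$. Since $\omega$ takes values in $\mathfrak{so}(N,1)$, (3.1) gives
$$\|V(j)\|\lesssim\int_0^j|\dot c\wedge\partial_\vartheta c|\,h\,dt .$$
For $k\le t\le j$ we have $h(t)\le e^{\ell_k}h(j)$. We use (2.1) with the vector $\psi(x)$, and then (3.4) and (3.5). This yields, uniformly in $j$,
$$|E_j(x)|\lesssim\sum_{k\ge0}e^{\ell_k}r_kD_k(I)D_k(L_{\psi(x)})\le A\sum_{k\ge0}(1+\rho_k)^\eta\min\{1,\rho_k\}\,D_k(L_{\psi(x)}).\tag{3.9}$$

Since $D_k(L_{\psi(x)})\le M\min\{1,\rho_k^{-1}\}$, it follows that $|E_j|\lesssim AM$. Thus $E_j$, $dU_j$ and $d\psi_j$ are bounded in $L^p(B_2)$. Along a subsequence they converge weakly, to limits $E$, $du$ and $d\psi$. The maps $U_j$ and $\psi_j$ converge boundedly almost everywhere, so the identity of Lemma 3.1 passes to the limit. Hence $\psi$ is a direction field on $B_2$ with defect $E$.

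**An improved bound for the defect.** Let $1\le a<b\le2$ and $\delta=b-a$. Put
$$m=\mathcal M_q(\mathbf 1_{B_b}\tau)+A/\delta.$$
We claim that for almost every $x\in B_{a+\delta/2}$ and all $k$,
$$D_k(L_{\psi(x)})\lesssim(m+AM)(1+\rho_k)^\eta.\tag{3.10}$$
If $3r_k>\delta/2$, this follows from $D_k(I)\le A/r_k$. Otherwise $k\ge2$ and $B_{3r_k}(x)\subset B_b$. For $y$ in this ball, (3.5) and (3.8) with $k-2$ in place of $k$ give
$$|L_{\psi(x)}du(y)|\le\tau(y)+2|\psi(x)-\psi(y)||du(y)|\lesssim\tau(y)+A\Big((1+\rho_k(x))^\eta+\Big(\frac{r_kM_0(y)}A\Big)^\eta\Big)M_0(y).$$
Taking the $L^q$-average in $y$ proves (3.10).

We also have $D_k(L_{\psi(x)})\le M/\rho_k$. Insert into (3.9) the product of this bound to the power $3\eta$ and of (3.10) to the power $1-3\eta$. The sum
$$\sum_k(1+\rho_k)^{2\eta}\rho_k^{-3\eta}\min\{1,\rho_k\}$$
is bounded independently of $x$. Pointwise bounds survive weak limits, so
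$$|E|\lesssim AM^{3\eta}(m+AM)^{1-3\eta}\qquad\text{in }B_{a+\delta/2}.$$

**Absorption.** Let $\mathcal T(b)=\int_{B_b}w\tau^2$. Since $\tau\le|du|$ and $p\ge2$, we have $\|\tau\|^p_{p,B_b}\le\mathcal T(b)$. By Hölder's inequality and the maximal theorem,
$$\int_{B_{a+\delta/2}}w|E|^2\lesssim A^2\big(\mathcal T(b)^{1/p}+A/\delta\big)^{2-6\eta}.\tag{3.11}$$
Apply (2.2) with a cutoff between $B_a$ and $B_{a+\delta/2}$. Its last term is at most
$$C\delta^{-1}\|du\|_{q,B_2}^{p-1}\|\psi\|_{s,B_2}\lesssim\delta^{-1}A^{p-1/2}.$$
With Young's inequality and (3.2) we arrive at
$$\mathcal T(a)\le\tfrac12\mathcal T(b)+C\delta^{-2}A^\nu .$$
Lemma A.1 gives $\mathcal T(\frac32)\lesssim A^\nu$. Then (3.11) with $a=1$ and $b=\frac32$ gives $\int_{B_1}w|E|^2\lesssim A^\nu$. This proves (1.6) with $2\sigma=\nu-p+1$. ∎

### 3.3 Flattening the connection: Proof of Theorem 1.4 (II)

In $\mathbb R^n$ we can control the defect by the pointwise size of $du\wedge du$. Equation (1.5) is an identity between one-forms and does not involve $g$. We therefore construct $\psi$ with the Euclidean structure, and use $g$ only through (2.2). For $1\le b\le2$ let
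$$J(b)=\int_{B_b}|du\wedge du|^{n/2},\qquad |du\wedge du|^2=\sum_{i<j}|\partial_iu\wedge\partial_ju|^2.$$

**Lemma 3.2.** *Let $n\ge5$ and let $\varepsilon$ be small. For each $b\in[1,2]$ there is a direction field on $B_b$ with*
$$\|E\|_n\lesssim J(b)^{2/n},\qquad\int_{B_b}w|E|^2\lesssim A^2J(b)^{4/n},\qquad\|\psi\|_s\lesssim A+J(b)^{2/n}.$$

*Proof.* Let $T$ be the Iwaniec–Lutoborski homotopy operator of $B_b$, recalled in Appendix A. It maps $L^{n/3}$ to $L^{n/2}$, and $L^{n/2}$ to $W^{1,n/2}\subset L^n$. Put $\alpha=u^*\omega$. Approximating $u$ by smooth $\mathbb R^N$-valued maps shows that $F:=d\alpha+\alpha\wedge\alpha=u^*K$. Hence
$$\|\alpha\|_n\lesssim\varepsilon,\qquad\|F\|_{n/2}\lesssim J(b)^{2/n}\lesssim\varepsilon^2.$$

By the contraction principle in $L^n$, there is an $\mathfrak{so}(N,1)$-valued one-form $\Xi$ with
$$\Xi=T\Theta,\qquad \Theta=F-\alpha\wedge\Xi-\Xi\wedge\alpha+\Xi\wedge\Xi,\qquad\|\Xi\|_n+\|\Theta\|_{n/2}\lesssim\|F\|_{n/2}.$$
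The curvature of $\alpha'=\alpha-\Xi$ is $F'=\Theta-dT\Theta\in L^{n/2}$. The Bianchi identity gives
$$d\Theta=dF'=F'\wedge\alpha'-\alpha'\wedge F'\in L^{n/3}.$$
So $F'=Td\Theta$ and $\|F'\|_{n/2}\lesssim\varepsilon\|F'\|_{n/2}$. Thus $F'=0$.

Next, solve $Y=Y_*-T(\alpha'Y)$ in $L^n(B_b,\mathbb R^{N+1})$, again by contraction. Then $Y\in W^{1,n/2}$, and
$$\|Y-Y_*\|_n\lesssim\varepsilon,\qquad\|Y-Y_*\|_1\lesssim\|\alpha'\|_2\|Y\|_2\lesssim A+J(b)^{2/n}.\tag{3.12}$$
Let $Z=dY+\alpha'Y\in L^{n/2}$. Since $F'=0$, we have $d(\alpha'Y)=-\alpha'\wedge Z$. The homotopy formula gives $Z=-T(\alpha'\wedge Z)$, and so $Z=0$.

It follows that $\|Y\|^2$ is constant, and by (3.12) it equals $-1+O(\varepsilon)$. The Sobolev function $h$ then satisfies $|h|\ge\frac12$. So it has constant sign, and it is positive by (3.12). Hence a constant multiple of $Y$ takes values in $\mathbb H$. Since $dY+\alpha Y=\Xi Y$, Lemma 3.1 shows that $\psi=\hat Y/h$ satisfies (1.5) with $|E|\lesssim|\Xi|$. In particular $|d\psi|\lesssim|du|+|\Xi|\in L^n$.

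The first estimate is now clear. The third follows from (3.12) and (A.1). For the second, we use $|\Xi|\lesssim I_1(\mathbf 1_{B_b}|\Theta|)$ and the Fefferman–Phong inequality (A.2):
$$\int_{B_b}|du|^{n-2}|\Xi|^2\le\|du\|_n^{n-4}\,\big\||du|\,\Xi\big\|_{n/2}^2\lesssim A^2\|\Theta\|_{n/2}^2.\qquad∎$$

Now let $n\in\{5,6\}$, $1\le a<b\le2$ and $\delta=b-a$. Take the direction field of Lemma 3.2 on $B_b$. By (2.1), and because $n/2\ge2$,
$$|du\wedge du|^{n/2}\lesssim|du|^{n/2}\tau^{n/2}\le w\tau^2.$$
So (2.2) gives
$$J(a)\lesssim\int_{B_a}w(\tau^2+|E|^2)\lesssim A^2J(b)^{4/n}+\delta^{-1}A^{n-1}\big(A+J(b)^{2/n}\big).\tag{3.13}$$
Since $2n/(n-4)\ge n$ for $n=5,6$, Young's inequality yields
$$J(a)\le\tfrac12J(b)+C\delta^{-2}A^n.$$
The function $J$ does not depend on the choice of direction field, so Lemma A.1 gives $J(\frac32)\lesssim A^n$.

Finally take the direction field for $b=\frac32$. By (3.13) with $a=1$, the integral in (1.6) is at most $C(A^6+A^n)\lesssim A^n$. By Lemma 3.2 and $|d\psi|\lesssim|du|+|E|$, both $\|\psi\|_1$ and the mean oscillation of $\psi$ on balls in $B_{3/2}$ are at most $CA$. The John–Nirenberg inequality gives the second estimate in (1.6). ∎

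## 4 Discontinuous solutions: Proof of Theorems 1.1 (ii) and 1.2 (ii)

### 4.1 The target

Let $\mathcal N=(\mathbb R/2\pi\mathbb Z)^2$, with a smooth metric which for $|v|\le1$ equals
$$H\,dt^2+dv^2,\qquad H(t,v)=e^{-\kappa(t)v^2},\qquad\kappa(t)=3+\sin t.$$
We embed $\mathcal N$ isometrically into some $\mathbb R^N$. Equation (1.1) does not depend on the embedding.

Our maps wind infinitely often around the closed geodesic $\{v=0\}$, inside the band $|v|\le V(t)$, where
$$V(t)=\beta\,b(t)(2+\cos t),\qquad b(t)=t^{-1/2},\qquad t\ge t_0 .$$
The constant $\beta>0$ is chosen below, and $t_0$ is large. We have $-\cos t+\kappa(2+\cos t)\ge1$, and the periodic function $\kappa'(2+\cos t)^2$ has mean value $2$. Therefore
$$V\approx b,\qquad|V'|+|V''|\lesssim b,\qquad V''+\kappa V\approx b,\tag{4.1}$$
$$\frac12\int_{t_0}^t\kappa'V^2=\beta^2\log\frac t{t_0}+O(1).\tag{4.2}$$

In both examples we construct a locally Lipschitz solution of finite energy outside a point $o$. There are cutoffs $\chi_j\to1$ which vanish near $o$ and satisfy $\|d\chi_j\|_p\to0$: interpolate linearly in $\log\operatorname{dist}(\cdot,o)$ between the radii $e^{-2j}$ and $e^{-j}$. Then $\chi_ju\to u$ in $W^{1,p}$, and testing with $\chi_j\varphi$ shows that (1.1) holds across $o$.

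### 4.2 A ladder: Proof of Theorem 1.2 (ii)

**The space.** Consider the metric graph with vertices $(k,\pm)$, $k\ge0$. It has three edges of generation $k$, each of length $2^{-k}$: two *rails* from $(k,\pm)$ to $(k+1,\pm)$, and a *rung* from $(k,+)$ to $(k,-)$. Its completion $X$ has one more point $o$.

On an edge $e$ of generation $k$, let $\mu$ be $c_e2^{-k(p-1)}$ times arclength, with constants $c_e\approx1$ to be chosen. Let $df=f'$ be the derivative along the edges. Then
$$\mu(B_r(x))\approx r\big(r+\operatorname{dist}(x,o)\big)^{p-1},$$
which gives (1.3).

We check (1.4) with $q=1$. If $r\le\operatorname{dist}(x,o)/100$, the ball is an interval or a tripod with comparable weights, and the inequality is elementary. For larger $r$ it suffices to treat the unions $X_j$ of all edges of generation at least $j$. If $I_i$ is the integral of $|f'|$ over generation $i$ with respect to arclength, then
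$$\int_{X_j}|f-f(j,+)|\,d\mu\lesssim\sum_{k\ge j}2^{-kp}\sum_{i=j}^kI_i\lesssim\sum_{i\ge j}2^{-ip}I_i\lesssim2^{-j}\int_{X_j}|f'|\,d\mu .$$
So $X$ is a $p$-space.

Suppose that $u$ maps each edge $e$ with constant speed onto a geodesic of length $l_e$. Its energy is $\sum_e c_el_e^p$. The equation holds at a vertex if the three outgoing unit tangents, multiplied by the *tensions* $c_el_e^{p-1}$, add up to zero.

**The map.** Put
$$a(t)=b(t)^{(p-2)/p},\qquad\beta^2=\frac{(p-1)(p-2)}{2p},\qquad t_{k+1}=t_k+a(t_k).$$
Then $t_k\to\infty$, $a^p=b^{p-2}$, and $a^{p-1}=t^{-\beta^2}$.

A curve $(t,v(t))$ is a geodesic if there is a function $P>0$ with
$$P'=-\tfrac12\kappa'v^2P,\qquad(H^{-1}Pv')'=-\kappa vP.\tag{4.3}$$
Indeed, these equations say that the tangent vector $H^{-1}P(\partial_t+v'\partial_v)$ is parallel. Eliminating $P$ gives
$$v''=-\kappa Hv-\big(\tfrac12\kappa'v^2+2\kappa vv'\big)v'=-\kappa v+O\big((|v|+|v'|)^3\big).$$
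We solve this equation on each short interval $[t_k,t_{k+1}]$, with $v=V$ at the endpoints. The contraction principle gives a solution with $|v-V|\lesssim a^2b$ and $|v'-V'|\lesssim ab$. By (4.1),
$$-(v-V)''=V''+\kappa V+O(a^2b+b^3)\approx b .$$
Hence $v'$ has a positive jump of size $\approx ab$ at each $t_k$, $k\ge1$.

Let $P$ be the continuous solution of the first equation in (4.3) with $P(t_0)=t_0^{-\beta^2}$. Since $v^2-V^2=O(a^2/t)$ is integrable, (4.2) gives $P\approx a^{p-1}$.

Map the rails onto the arcs $(t,\pm v(t))$, $t_k\le t\le t_{k+1}$. Map the rungs onto the geodesics $\{t_k\}\times[-V(t_k),V(t_k)]$. We assign tensions as follows.

- A rail gets the length of the parallel vector above. This tension is $\approx a^{p-1}$, and $l_e\approx a$.
- A rung gets $H^{-1}P$ times the jump of $v'$. This tension is $\approx a^pb=b^{p-1}$, and $l_e\approx b$.

All vertices with $k\ge1$ are then balanced, and the resulting constants satisfy $c_e\approx1$. On the first rung we take $c_e=1$. As $b\le a$, the energy is at most
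$$C\sum_ka(t_k)^p\approx\int_{t_0}^\infty t^{-\beta^2}\,dt .$$
This is finite, because $\beta^2>1$ for $p>p_*$. So $u$ is weakly $p$-harmonic near $o$. It has no limit at $o$, since $t_k\to\infty$. ∎

### 4.3 A snowflake wall: Proof of Theorem 1.1 (ii)

We replace the two rails by the two halves of a cylinder. They are separated by a fractal wall on which $du$ vanishes although $u$ is not constant, as in Whitney's example [29]. Let $n\ge7$ and
$$\gamma=\frac73,\qquad\gamma_0=\frac\gamma{n-1}<1,\qquad\alpha=\frac\gamma{n-2}<\frac12,\qquad\beta^2=\frac{n-1}5>1 .$$
Put $a(t)=t^{-1/5}$ and $\delta(t)=t^{-3/10}$. Then
$$b=a\delta,\qquad a^2=\delta^{\gamma-1},\qquad a^{n-1}=t^{-\beta^2}.\tag{4.4}$$

**The domain.** Consider $\mathbb R\times[-1,1]\times S^{n-2}$ with the spheres over $y=\pm1$ collapsed to points. With the metric $dx^2+dy^2+(1-|y|)^2g_{S^{n-2}}$, it is bi-Lipschitz equivalent to the round cylinder $\mathbb R\times S^{n-1}$. We work instead with
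$$g_0=|y|^{-2\alpha}(dx^2+dy^2)+(1-|y|)^2g_{S^{n-2}} .$$

Let $\Phi$ be the map of Lemma B.1. It changes $1-|y|$ only by a bounded factor. So $\Phi\times\mathrm{id}$ turns $g_0$ into a metric comparable with the round one, and it sends $\{y=0\}$ to a null set. By Lemma B.1, a continuous function of $(x,y)$ that is smooth off $\{y=0\}$ and has bounded $g_0$-gradient becomes locally Lipschitz.

The round cylinder is conformal to $\mathbb R^n\setminus\{0\}$, with $x\to+\infty$ corresponding to the origin, and (1.1) is conformally invariant for $p=n$. It therefore suffices to find, on a half-cylinder $\{x>x_0\}$, a metric $g\approx g_0$ and a weakly $n$-harmonic map $u(x,y)$ of this class, with finite energy and with no limit as $x\to\infty$.

**A linear system.** Introduce $t$ by $x=\frac56t^{6/5}$, so that $dt=a\,dx$. We look for a map $u=(t,v(t,y))$ and a positive symmetric matrix field $G$ such that $u$ is critical for
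$$\int G_{ij}\langle\partial_iu,\partial_ju\rangle\,dt\,dy .$$
In terms of $P=HG_{11}$, $Q=HG_{12}$ and $R=G_{12}v_t+G_{22}v_y$, the Euler–Lagrange equations are
$$P_t+Q_y=-\tfrac12\kappa'v^2P,\tag{4.5}$$
$$\big(H^{-1}(Pv_t+Qv_y)\big)_t+R_y=-\kappa vP.\tag{4.6}$$
We solve them for $0<y<1$, with $v=Q=0$ at $y=0$ and $Q=R=0$ at $y=1$. We then extend $v,Q$ as odd functions of $y$, and $P,R$ as even functions. The fluxes $Q$ and $R$ are continuous across $y=0$ and vanish at $y=\pm1$. So the equations hold weakly on the whole half-strip, with no condition on test functions at $y=\pm1$.

**The profile.** For $0<y\le1$ let
$$W=y^\gamma+\delta^{\gamma-\gamma_0}y^{\gamma_0},\qquad f(t,y)=\frac1{I(t)}\int_0^y\frac{1-z}{W(t,z)}\,dz,\qquad v=V(t)f(t,y),$$
where $I(t)$ is chosen so that $f(t,1)=1$. Since $\gamma_0<1<\gamma$, we have $I\approx\delta^{1-\gamma}=a^{-2}$. Thus
$$v_y\approx\frac{a^2b(1-y)}W .\tag{4.7}$$
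The function $f$ is concave in $y$, and $1-f\lesssim(\delta/y)^{\gamma-1}$. Since $\delta$ is a power of $t$, we obtain for $j=1,2$
$$|\partial_t^jW|\lesssim\frac Wt,\qquad|\partial_t^jf|\lesssim\frac ft,\qquad|\partial_tf_y|\lesssim \frac{f_y}t,\qquad yf_y\le f,\qquad\int_0^1(1-f)\,dy\lesssim\delta.\tag{4.8}$$

**The first equation.** Let $P=F(t)\,W\,(1-y)^{n-2}$. We determine $F>0$ from $F(t_0)=t_0^{-\beta^2}$ and the linear equation
$$\frac d{dt}\int_0^1P\,dy=-\frac12\kappa'\int_0^1v^2P\,dy .\tag{4.9}$$
We have $\int_0^1P\,dy\approx F$. By (4.8), the right-hand side of (4.9) equals $-\frac12\kappa'V^2(1+O(\delta))\int_0^1P\,dy$. Since $\delta/t$ is integrable, (4.2) gives $F\approx a^{n-1}$. From (4.8), (4.9) and the $t$-derivative of (4.9) we also get
$$|P_t|+|P_{tt}|\lesssim P/t.$$

Define
$$Q=-\int_0^y\big(P_t+\tfrac12\kappa'v^2P\big)\,dz=\int_y^1\big(P_t+\tfrac12\kappa'v^2P\big)\,dz .$$
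The two expressions agree by (4.9). So (4.5) holds, and $Q$ vanishes at $y=0$ and $y=1$. Use the first expression for $y\le\frac12$ and the second for $y\ge\frac12$. As $W$ is increasing in $y$, and $W\approx 1$ for $y\ge\frac12$, we find
$$|Q|+|Q_t|\lesssim t^{-1}y(1-y)P.\tag{4.10}$$

**The second equation.** Define $R$ by (4.6) and $R(t,1)=0$. Along $u$, both $H^{-1}-1$ and its $t$-derivative are $O(1/t)$. By (4.8) and (4.10),
$$|v_t|\lesssim bf,\qquad v_{tt}=V''f+O(bf/t),\qquad|Qv_y|+|(Qv_y)_t|\lesssim Pbf/t .$$
Hence, by (4.1),
$$-R_y=Pf\big(V''+\kappa V+O(b/t)\big)\approx Pbf .$$
We have $fW\lesssim1$ everywhere and $fW\approx1$ for $y\ge\frac12$. Integration gives
$$R\approx a^{n-1}b(1-y)^{n-1}.$$

Now set $G_{11}=P/H$, $G_{12}=Q/H$ and $G_{22}=(R-G_{12}v_t)/v_y$. By (4.10), $|G_{12}v_t|\lesssim R/t$. With (4.7) we obtain
$$G_{11}\approx a^{n-1}W(1-y)^{n-2},\qquad G_{22}\approx a^{n-3}W(1-y)^{n-2},\qquad|G_{12}|\lesssim G_{11}/t.$$
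In the variables $(x,y)$ the coefficient matrix becomes
$$\tilde G=\begin{pmatrix}G_{11}/a&G_{12}\\G_{12}&aG_{22}\end{pmatrix}\approx a^{n-2}W(1-y)^{n-2}\,I.\tag{4.11}$$

**The metric.** By (4.4) and (4.7),
$$|\nabla_{x,y}u|\approx a\Big(1+\frac{\delta^\gamma}W\Big)\approx a\max\{1,(\delta/y)^{\gamma_0}\}.$$
Since $\alpha(n-2)=\gamma$ and $\gamma_0(n-2)=\gamma-\gamma_0$, it follows that
$$|du|_{g_0}^{n-2}=y^\gamma|\nabla_{x,y}u|^{n-2}\approx a^{n-2}W.\tag{4.12}$$
In particular, $|du|_{g_0}$ is bounded. Put
$$g=|y|^{-2\alpha}\sqrt{\det\tilde G}\;\tilde G^{-1}+\lambda^2(1-|y|)^2g_{S^{n-2}},$$
where the first term acts on the $(x,y)$-variables and $\lambda=\lambda(x,y)>0$. The norm $|du|_g$ does not depend on $\lambda$. So we can define $\lambda$ by
$$\lambda^{n-2}(1-|y|)^{n-2}|du|_g^{n-2}=\sqrt{\det\tilde G}.$$
By (4.11) and (4.12), $\lambda\approx1$ and $g\approx g_0$.

For every test field $\varphi$ we now have
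$$|du|_g^{n-2}\langle du,d\varphi\rangle_g\,d\mathrm{vol}_g=\tilde G_{ij}\langle\partial_iu,\partial_j\varphi\rangle\,dx\,dy\,d\mathrm{vol}_{S^{n-2}}.$$
A smooth test function on the round cylinder pulls back to a continuous function with $|\nabla_{x,y}\varphi|\lesssim|y|^{-\alpha}$. For such functions, (4.5) and (4.6) give (1.1) by integration by parts on each side of $y=0$.

The energy is at most
$$C\int_{t_0}^\infty\!\!\int_0^1(P+Rv_y)\,dy\,dt\lesssim\int_{t_0}^\infty t^{-(n-1)/5}\,dt,$$
which is finite because $n\ge7$. The first component of $u$ is $t$ modulo $2\pi$, so $u$ has no limit as $x\to\infty$. We pass to a small ball around the origin, remove the origin as in Section 4.1, and rescale. ∎

## A Some standard facts

**Calculus on $p$-spaces.** The first condition in (1.3) implies that $d$ is local and obeys the chain rule. Indeed, for Lipschitz $f$ and $F\in C^1$, at almost every $x$ it applies to $F(f)-c\cdot f$ for all vectors $c$ at once, and we take $c=\nabla F(f(x))$. Doubling and (1.4) imply that $d$ is closable in $L^p$ [5].

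By [8, Chapters 5 and 9], for $1\le s<pq/(p-q)$ and all small balls,
$$[f-f_{B_r}]_{s,B_r}\lesssim r\,[df]_{q,B_r}.\tag{A.1}$$
We also use reverse doubling, $\mu(B_{\lambda r})\lesssim\lambda^c\mu(B_r)$ for $\lambda\le1$, as well as the maximal theorem and the John–Nirenberg inequality [1, Chapter 3].

**The homotopy operator** [14]. For a ball $B\subset\mathbb R^n$ and $1<r<\infty$, there is a bounded operator $T$, independent of $r$, from $k$-forms in $L^r(B)$ to $(k-1)$-forms in $W^{1,r}(B)$. It satisfies $|T\beta|\lesssim I_1(\mathbf 1_B|\beta|)$, where $I_1$ is the Riesz potential of order one. If $k\ge1$ and $\beta,d\beta\in L^r$, then $\beta=dT\beta+Td\beta$.

**The Fefferman–Phong inequality** [3, 19]. For $1<r<q\le n$,
$$\|V\,I_1f\|_{L^r(\mathbb R^n)}\lesssim\Big(\sup_{B_\rho\subset\mathbb R^n}\rho\,[V]_{q,B_\rho}\Big)\|f\|_{L^r(\mathbb R^n)}.\tag{A.2}$$
We use it with $r=n/2$ and $V=\mathbf 1_{B_2}|du|$, for which the supremum is at most $CA$.

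**Lemma A.1** ([7, Lemma 6.1]). *Let $f\ge0$ be bounded on $[\frac32,2]$. If $f(a)\le\frac12f(b)+H(b-a)^{-2}$ for all $\frac32\le a<b\le2$, then $f(\frac32)\lesssim H$.*

## B Straightening a snowflake strip

The following is a periodic version of the bi-Lipschitz parametrization of Grushin planes due to Romney and Vellis [22].

**Lemma B.1.** *Let $0<\alpha<\frac12$. There is a homeomorphism $\Phi$ of $\mathbb R\times[-1,1]$ which commutes with a nonzero horizontal translation, is a diffeomorphism up to the boundary on $\{y\ne0\}$, and satisfies*
$$|\Phi(z)-\Phi(z')|\approx\frac{|z-z'|}{(|z-z'|+|y|+|y'|)^\alpha}\qquad\text{for }z=(x,y),\ z'=(x',y'),\ |z-z'|\le1.\tag{B.1}$$
*Consequently $|D\Phi\,\xi|\approx|y|^{-\alpha}|\xi|$, and $\Phi(\{y=0\})$ is a null set. If $u$ is continuous, and smooth off $\{y=0\}$ with $|\nabla u|\lesssim|y|^{-\alpha}$, then $u\circ\Phi^{-1}$ is locally Lipschitz.*

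*Proof.* The circle with the distance $|z-z'|^{1-\alpha}$ is a metric quasicircle of Assouad dimension $1/(1-\alpha)<2$. By Herron and Meyer [12], every such quasicircle is bi-Lipschitz equivalent to a planar quasicircle $\Sigma$. So there is an orientation preserving homeomorphism $\phi:S^1\to\Sigma$ with $|\phi(z)-\phi(z')|\approx|z-z'|^{1-\alpha}$.

Let $\mathcal R_\pm$ be Riemann maps from the two sides of $S^1$ onto the two sides of $\Sigma$. The maps $\mathcal R_\pm^{-1}\circ \phi$ are quasisymmetric on $S^1$. Their Douady–Earle extensions [4] are quasiconformal diffeomorphisms which are bi-Lipschitz for the hyperbolic metrics. Composing with $\mathcal R_\pm$ extends $\phi$ to a quasiconformal map of the sphere. After a Möbius transformation it fixes $\infty$, and hence it is quasisymmetric on $\mathbb C$.

Let $z,z'$ be close to $S^1$, and let $\rho=\operatorname{dist}(z,S^1)$. Quasisymmetry gives $\operatorname{dist}(\phi(z),\Sigma)\approx\rho^{1-\alpha}$, and
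$$|\phi(z)-\phi(z')|\approx|z-z'|^{1-\alpha}\qquad\text{if }|z-z'|\ge\rho/2.$$
If $|z-z'|\le\rho/2$, the hyperbolic bi-Lipschitz bound and Koebe's distortion theorem give $|\phi(z)-\phi(z')|\approx\rho^{-\alpha}|z-z'|$.

For small $c>0$, the image of the annulus $\{e^{-c}\le|z|\le e^c\}$ is a compact annulus with smooth boundary. We map it back onto the round annulus by a smooth diffeomorphism that preserves the orientation and the inner boundary component. Lifting the composition through $(x,y)\mapsto e^{c(y+ix)}$ gives $\Phi$ and (B.1).

The bound for $D\Phi$ follows from (B.1). So does the fact that $\Phi(\{y=0\})$ has dimension $1/(1-\alpha)<2$. Finally, integrating $|\nabla u|$ along at most three vertical and horizontal segments bounds $|u(z)-u(z')|$ by a constant times the right-hand side of (B.1). ∎
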